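# Exponential mixing and power-saving equidistribution in strictly convex Hilbert geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hilbert geodesic flow of a geometrically finite quotient of a strictly convex domain with $C^1$ boundary is exponentially mixing for the Sullivan measure. Orbits and closed geodesics equidistribute with power-saving errors. The results hold more generally for all strongly positively recurrent groups, with no assumption on the cusps, the critical exponent or the Zariski closure.

## 1. Introduction

Let $\Omega\subset\mathbf P(V)$ be a strictly convex domain with $C^1$ boundary. Let $d$ be its Hilbert metric, $g^t$ the geodesic flow on $S\Omega$, and $\pi:S\Omega\to\Omega$ the projection. Let $\Gamma\le\operatorname{Aut}(\Omega)$ be discrete and non-elementary, with limit set $\Lambda$ and critical exponent $\delta\in(0,\infty)$. Torsion is allowed. Fix $o\in\Omega$ and put $|\gamma|=d(o,\gamma o)$. Write $(\mu_x)$ for the Patterson–Sullivan density, and $m,m_\Gamma$ for the Sullivan measures on $S\Omega$ and $S\Omega/\Gamma$.

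### Previous results

Zhu [Z] proved that $m_\Gamma$ is finite when $\Gamma$ acts geometrically finitely on $\Omega$. He also proved that finiteness implies mixing and equidistribution of orbits and closed geodesics. Blayac [B] and Blayac–Zhu [BZ] extended these implications to rank-one domains. The paper [BZ] also proves finiteness when $\Gamma$ is only *geometrically finite on $\partial\Omega$*, meaning that every limit point is conical or bounded parabolic. Relatively Anosov groups are treated in [BCZZ], and Wen [W] proved finiteness for strongly positively recurrent groups in that framework. These results give no rates.

Rates are known in two main situations.

* **Compact non-wandering set.** Delarue–Monclair–Sanders [DMS] proved exponential mixing for closed strictly convex projective manifolds. They and Chow–Sarkar [CS] proved exponential mixing and prime orbit theorems with power saving for classes of Anosov groups.
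* **Rank-one locally symmetric spaces.** Li–Pan [LP] proved exponential mixing for geometrically finite real hyperbolic manifolds with cusps. Khalil [K] covered all geometrically finite rank-one locally symmetric spaces.

For certain cusped higher-rank representations of Fuchsian groups, Kim–Oh–Pan [KOP] recently proved local mixing with polynomial errors. They state exponential mixing of the associated non-compact base flow as an expectation.

### The new results

For a compact set $K\subset\Omega$, let $\Gamma_K$ be the set of $h\in\Gamma$ for which there are $x\in K$ and $y\in hK$ such that the open segment $(x,y)$, possibly empty, misses $\Gamma K$. Following Schapira–Tapie [ST], call $\Gamma$ *strongly positively recurrent* (SPR) if
$$\sum_{h\in\Gamma_K}e^{-s|h|}<\infty\quad\text{for some non-empty compact }K\text{ and some }s\in(0,\delta).\tag{1.1}$$

Let $\|\cdot\|_\alpha$ be the supremum norm plus the $\alpha$-Hölder seminorm. On $S\Omega$ we use the metric $d_S(v,w)=\max_{0\le t\le1}d(\pi g^tv,\pi g^tw)$. On $\bar\Omega$ we use the Euclidean metric of an affine chart.

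**Theorem A.** *Suppose that $\Gamma$ is SPR. Fix $\alpha\in(0,1]$ and a sufficiently large compact set $K'\subset\Omega$. There is $c>0$ such that the following hold.*

*(i) The measure $m_\Gamma$ is finite, and $m_\Gamma\{v:d(\pi v,\Gamma o)>r\}=O(e^{-cr})$. Put $\bar m=m_\Gamma/\|m_\Gamma\|$.*

*(ii) For functions $F,G$ on $S\Omega/\Gamma$ and $t\ge0$,*
$$\int F\cdot G\circ g^t\,d\bar m=\bar m(F)\bar m(G)+O\big(e^{-ct}\|F\|_\alpha\|G\|_\alpha\big).$$

*(iii) For $x,y\in\Omega$ and functions $\Phi$ on $\bar\Omega\times\bar\Omega$,*
$$\delta\|m_\Gamma\|e^{-\delta T}\sum_{d(x,\gamma y)\le T}\Phi(\gamma y,\gamma^{-1}x)=\int\Phi\,d(\mu_x\otimes\mu_y)+O_{x,y}\big(e^{-cT}\|\Phi\|_\alpha\big).$$

*(iv) Let $\mathcal P(T)$ be the set of primitive periodic orbits $\mathfrak c$ of period $\ell(\mathfrak c)\le T$ whose projection to $\Omega/\Gamma$ meets the image of $K'$. For $T\ge1$,*
$$\sum_{\mathfrak c\in\mathcal P(T)}\frac1{\ell(\mathfrak c)}\int_{\mathfrak c}F=\operatorname{li}(e^{\delta T})\,\bar m(F)+O\big(e^{(\delta-c)T}\|F\|_\alpha\big).$$

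**Theorem B.** *If $\Gamma$ is geometrically finite on $\partial\Omega$, in particular if it is geometrically finite in the sense of [Z], then $\Gamma$ is SPR and one compact set meets all closed geodesics. Hence Theorem A holds, with (iv) counting all primitive oriented closed geodesics. Their number up to length $T$ is $\operatorname{li}(e^{\delta T})+O(e^{(\delta-c)T})$.*

Thus, for geometrically finite groups, every conclusion of Zhu's main theorem holds with an exponential rate. The new content is (ii)–(iv); finiteness and the SPR property have counterparts in [W]. To my knowledge these rates are new already for non-hyperbolic cusped convex projective surfaces of finite volume. For geometrically infinite groups I know of no result of this generality even in real hyperbolic space. We do not treat domains that are not strictly convex, or groups that have finite Sullivan measure without being SPR.

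### Method

We do not construct a Markov partition. Instead we write a piece of the Patterson–Sullivan measure as the stationary measure of a contracting random walk with an exponential moment (§4). This uses greedy subtraction, an idea of Connell–Muchnik [CM] that Li applied to convex cocompact groups [LNP, Appendix].

We then prove a Dolgopyat estimate [D] for this walk (§5). It needs no doubling property and no uniform hyperbolicity of the flow. It combines a linear model, in the spirit of [DMS], with cylinders as in Stoyanov [S], local norms as in Dyatlov–Jin [DJ], and large deviations as in Li–Pan–Sarkar [LPS]. Renewal theory gives mixing (§6), and the Margulis–Roblin method [R] gives counting (§7).

Unnumbered constants $c,C>0$ may change from line to line.

## 2. Preliminaries

We use the following standard facts; see [CLT, CrM, BZ].

* **(H1)** Closed metric neighbourhoods of convex sets are convex. In particular, the ray $[x,\xi)$ lies within $d(x,y)$ of $[y,\xi)$.
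* **(H2)** Segments joining two disjoint compact subsets of $\bar\Omega$ pass within bounded distance of $o$. Sequences at bounded distance from each other have the same limits in $\partial\Omega$.
* **(H3)** Along a ray, the distance to another ray with the same endpoint tends to $0$.
* **(H4)** If $\gamma_ko\to\xi\in\partial\Omega$ and $\gamma_k^{-1}o\to\eta$, then $\gamma_k\to\xi$ locally uniformly on $\bar\Omega\setminus\{\eta\}$. Every pair $\xi,\eta\in\Lambda$ arises in this way. The limit set of a non-elementary subgroup is perfect, and lies in every non-empty closed subset of $\partial\Omega$ invariant under that subgroup.

### A linear model

Let $\mathcal C\subset V$ be an open convex cone over $\Omega$. Lift points to $\bar{\mathcal C}$, and lift $\Gamma$ to linear maps preserving $\mathcal C$. For $x\in\mathcal C$ put $\|u\|_x=\max_l|l(u)|/l(x)$, where $l$ ranges over the linear forms positive on $\mathcal C$. Birkhoff's formula reads $e^{2d(x,y)}=\|x\|_y\|y\|_x$.

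The associated operator norm on $\operatorname{End}V$ depends only on $[x]\in\Omega$. It is equivariant for the action $\gamma\cdot E=\gamma E\gamma^{-1}$, and
$$\|E\|_x\le e^{2d(x,y)}\|E\|_y.\tag{2.1}$$

For $\xi\in\partial\Omega$, let $\xi^*$ be a supporting form at $\xi$, positive on $\mathcal C$. Put $E_\xi=\xi\otimes\xi^*$, scaled so that $\|E_\xi\|_o=1$. Then $\|E_\xi\|_x=\|\xi\|_x\,\xi^*(x)$. As $z\to\xi$, the forms realising $\|x\|_z$ converge projectively to $\xi^*$. Hence the Busemann function is
$$\beta_\xi(x,y)=\lim_{z\to\xi}\big(d(x,z)-d(y,z)\big)=\tfrac12\log\big(\|E_\xi\|_x/\|E_\xi\|_y\big).$$

Give $\partial\Omega$ the metric $\varrho(\xi,\xi')=\|E_\xi-E_{\xi'}\|_o$. It induces the usual topology. It dominates a multiple of the Euclidean metric, since $\xi=[E_\xi o]$. **Diameters and Lipschitz norms $\|f\|$ on $\partial\Omega$ refer to $\varrho$ unless stated otherwise.** Lipschitz norms include the supremum norm. Put
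$$\sigma(\gamma,\xi)=\beta_\xi(\gamma^{-1}o,o),\qquad Q(\eta,\xi)=\operatorname{tr}(E_\eta E_\xi),\qquad q=\tfrac12\log Q.$$
The function $Q$ is symmetric, Lipschitz and non-negative, and vanishes exactly on the diagonal. Also
$$\gamma\cdot E_\xi=e^{2\sigma(\gamma,\xi)}E_{\gamma\xi},\qquad q(\gamma\eta,\gamma\xi)=q(\eta,\xi)-\sigma(\gamma,\eta)-\sigma(\gamma,\xi).\tag{2.2}$$
For $x$ on the geodesic $(\eta\xi)$, choose lifts with $x=\eta+\xi$. Then $\|\eta\|_x=\|\xi\|_x=1$, so $Q(\eta,\xi)=\|E_\eta\|_x\|E_\xi\|_x$. Thus $-q/2$ is the Gromov product at $o$.

### The flow space

Use coordinates $v=(\eta,\xi,s)$, where $\eta,\xi$ are the backward and forward endpoints and $s=\beta_\eta(\pi v,o)$. The flow translates $s$, and
$$\gamma(\eta,\xi,s)=(\gamma\eta,\gamma\xi,s-\sigma(\gamma,\eta)).$$
Normalise $\mu=\mu_o$ to be a probability measure. Its support is $\Lambda$, and
$$d\mu_x=e^{-\delta\beta_\xi(x,o)}d\mu,\qquad d(\gamma^{-1}_*\mu)=e^{-\delta\sigma(\gamma,\cdot)}d\mu,\qquad dm=e^{-\delta q(\eta,\xi)}d\mu(\eta)\,d\mu(\xi)\,ds.$$
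Let $\mathcal N=\operatorname{supp}m$. For a function $\psi$ on $S\Omega$ write $\bar\psi=\sum_\gamma\psi\circ\gamma$. The quotient measure is normalised by $m_\Gamma(\bar\psi)=m(\psi)$.

Put $A_v=e^{-2s}E_\eta$ and $B_v=e^{2s}E_\xi/Q(\eta,\xi)$. Both have norm $1$ at $\pi v$. Define the $\Gamma$-invariant quantity
$$D(v,w)=\|A_v-A_w\|_{\pi v}+\|B_v-B_w\|_{\pi v},$$
and set $\|F\|=\|F\|_\infty+\sup_{v\ne w}|F(v)-F(w)|/D(v,w)$. By (2.1), $\|F\circ g^t\|\le e^{4|t|}\|F\|$. For $\psi$ supported in a fixed compact set, $\|\psi\|$ is comparable to the Lipschitz norm in the coordinates $(\eta,\xi,s)$, and $\|\bar\psi\|\le C\|\psi\|$.

We have $\pi g^tw=[(1+e^{2t}B_w)A_wx]$ for every $x\in\mathcal C$. Taking $x=\pi v$ gives $\min(1,d_S)\le CD$.

It suffices to prove Theorem A with $\|F\|,\|G\|,\|\Phi\|_1$ in place of the Hölder norms. Indeed, for $\alpha<1$ and real $F$, the function $\inf_w(F(w)+Ld_S(\cdot,w))$ is invariant and $L$-Lipschitz, and is within $L^{-\alpha/(1-\alpha)}$ of $F$ if $\|F\|_\alpha\le1$. One takes $L$ to be a small power of $e^t$ or $e^T$, and treats $\Phi$ in the same way.

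### Shadows and contraction

Let $\mathcal O_R(\gamma)$ be the set of $\xi$ such that $[o,\xi)$ meets $\bar B(\gamma o,R)$. On $\gamma^{-1}\mathcal O_R(\gamma)$ we have $|\gamma|-2R\le\sigma(\gamma,\cdot)\le|\gamma|$. Hence
$$\mu(\mathcal O_R(\gamma))\le e^{2\delta R}e^{-\delta|\gamma|}.\tag{2.3}$$
If $|h|\le|\gamma|$ and $\mathcal O_R(h)\cap\mathcal O_R(\gamma)\neq\emptyset$, then
$$\mathcal O_R(\gamma)\subset\mathcal O_{5R}(h).\tag{2.4}$$
To see this, take $\zeta$ in the intersection and $\xi\in\mathcal O_R(\gamma)$. The ray $[o,\zeta)$ is within $3R$ of $[o,\xi)$ at time $|\gamma|$, and so also at time $|h|$ by (H1). At time $|h|$ it is within $2R$ of $ho$.

**Lemma 2.1.** *Fix $R>0$.*

*(a) If $|\gamma|$ is large enough, $\gamma$ is $\frac12$-Lipschitz on $\{\sigma(\gamma,\cdot)\ge|\gamma|-R\}$.*

*(b) There are $C$ and $\theta<1$ with the following property. If $h_1,\dots,h_j$ are distinct, $|h_0|\le|h_i|$ for all $i$, and $Z\subset\bigcap_{i=0}^j\mathcal O_R(h_i)$, then $\operatorname{diam}(h_0^{-1}Z)\le C\theta^j$.*

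*Proof.* (a) We have $\|\gamma\|_o=\|\gamma o\|_o$, so $\|\gamma\|_o\|\gamma^{-1}\|_o=e^{2|\gamma|}$. Any limit of $\gamma/\|\gamma\|_o$ as $|\gamma|\to\infty$ is non-zero and preserves $\bar{\mathcal C}$, so it does not vanish on $\mathcal C$. By (H2) it has rank one. Therefore all limits of the operators $E\mapsto e^{-2|\gamma|}\gamma\cdot E$ have rank one, and their second exterior powers tend to $0$. Positivity gives $\|E_\xi+E_{\xi'}\|_o\ge1$, so $\varrho(\xi,\xi')\asymp|E_\xi\wedge E_{\xi'}|$. Now apply (2.2).

(b) For $\xi\in Z$, the point $h_io$ is within $2R$ of the point of $[o,\xi)$ at time $|h_i|$. By discreteness, boundedly many $|h_i|$ lie in any unit interval. Let $L$ be the threshold in (a) for $8R$. Select $g_0=h_0,g_1,\dots,g_k$ among the $h_i$, with $|g_i|\ge|g_{i-1}|+L$ and $k\ge cj-1$. For $\xi\in Z$,
$$\sigma(g_{i-1}^{-1}g_i,g_i^{-1}\xi)=\beta_\xi(g_{i-1}o,g_io)\ge|g_{i-1}^{-1}g_i|-8R.$$
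So $\operatorname{diam}(g_{i-1}^{-1}Z)\le\frac12\operatorname{diam}(g_i^{-1}Z)$ for each $i$. ∎

**Lemma 2.2.** *For every $R$ there is $T_R$ with the following property. If $x,x'\in\bar B(o,R)$ and $y,y'\in\bar B(\gamma o,R)$, then every point of $[x',y']$ farther than $T_R$ from both endpoints is within distance $1$ of $[x,y]$.*

*Proof.* There is $T$ such that, if $|\gamma|\ge T$, some point of $[x',y']$ within $T$ of $x'$ is within $1$ of $[x,y]$. Otherwise a limit of counterexamples would give, by (H2), two rays contradicting (H3). Applying this to $\gamma^{-1}$ gives the same at the other end. Conclude by (H1). For $|\gamma|<T$ the statement is vacuous once $T_R$ is large. ∎

### Proof of Theorem B

We use two results on groups geometrically finite on $\partial\Omega$, from [BZ, §8]. For the stronger notion of geometric finiteness they also appear in [Z].

* There is an invariant family of pairwise disjoint open horoballs, centred at the parabolic points and forming finitely many orbits, whose complement in $\pi(\mathcal N)$ lies in $\Gamma\bar B(o,R')$ for some $R'$.
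* The stabiliser of each parabolic point has critical exponent less than $\delta$.

No horoball contains a complete geodesic. So every closed geodesic meets the image of $\bar B(o,R')$.

For large $|\gamma|$, choose $\eta,\xi\in\Lambda$ at a definite Euclidean distance from $\gamma o$ and $\gamma^{-1}o$ respectively. By (H4) and (H2), the geodesic $(\eta,\gamma\xi)$ passes within a uniform distance $R''$ of both $o$ and $\gamma o$.

Take $K=\bar B(o,R'+R''+1)$, and let $\gamma\in\Gamma_K$ be large. By Lemma 2.2, the part of this geodesic between $o$ and $\gamma o$ avoids $\Gamma\bar B(o,R')$, apart from end pieces of bounded length. The middle piece therefore lies in a single horoball $H$ of the family. Both $H$ and $\gamma^{-1}H$ meet a fixed ball about $o$.

Only finitely many horoballs of the family meet that ball, since they contain disjoint unit balls inside a larger ball. So $\Gamma_K$ lies in the union of a finite set and finitely many sets $h_1Ph_2$, where $P$ stabilises a parabolic point. This gives (1.1). ∎

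## 3. Recurrence

From now on assume (1.1). Moving $o$ if necessary, arrange that
$$o\in K\subset\bar B(o,R_0),\qquad\bar B(o,R_0+1)\subset K'\subset\bar B(o,R_1).$$
Let $N(\gamma)=N(\gamma^{-1})$ be the number of $h\in\Gamma$ such that $hK$ meets $[o,\gamma o]$. The following type of estimate is familiar in negative curvature; compare [ST, GST].

**Lemma 3.1.** *There are $\epsilon_0>0$ and $s_1\in(0,\delta)$ such that:*

*(a) The set $\mathcal E=\{\gamma:N(\gamma)\le\epsilon_0|\gamma|\}$ satisfies $\sum_{\gamma\in\mathcal E}e^{-s_1|\gamma|}<\infty$.*

*(b) Outside a set of $\xi$ of $\mu$-measure $O(e^{-cT})$, the initial segment of length $T$ of $[o,\xi)$ meets $hK$ for more than $\epsilon_0T$ elements $h$.*

*Proof.* Given $\gamma$, start with $\gamma_0=e$ and $x_0=o$. While $\gamma_i\ne\gamma$, let $y_i$ be the last point of $[o,\gamma o]$ in $\gamma_iK$.

* If $y_i=\gamma o$, put $x_{i+1}=\gamma o$ and $\gamma_{i+1}=\gamma$.
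* Otherwise, let $x_{i+1}$ be the infimum along the segment of the points of $\Gamma K$ strictly after $y_i$. Choose $\gamma_{i+1}$ so that $\gamma_{i+1}K$ contains $x_{i+1}$ and a point of the segment strictly after $y_i$.

The $\gamma_i$ are distinct, so the process stops within $N(\gamma)$ steps. The increments $h_i=\gamma_{i-1}^{-1}\gamma_i$ lie in $\Gamma_K$, and $\sum_{i\le j}|h_i|\le|\gamma_j|+3R_0j$.

Let $\mathcal B$ be the set of products $g=h_1\cdots h_j$ with $h_i\in\Gamma_K$, $\sum|h_i|\le|g|+3R_0j$ and $j\le\epsilon_0(|g|+R_0)$. Put $M=e^{3R_0s}\sum_{\Gamma_K}e^{-s|h|}\ge1$. Choose $\epsilon_0$ so that $s_1=s+\epsilon_0\log(2M)<\delta$. Then
$$\sum_{g\in\mathcal B}e^{-s_1|g|}\le C\sum_j(2M)^{-j}M^j<\infty.$$
Since $\mathcal E\subset\mathcal B$, this proves (a).

For (b), let $U_T$ be the set of $z\in\bar\Omega\setminus\bar B(o,T)$ such that the initial segment of length $T$ of $[o,z]$ meets $hK$ for at most $\epsilon_0T$ elements $h$. This set is open. Suppose that $\gamma o\in U_T$ and $|\gamma|>T+R_0$. Take the first $j$ with $d(o,x_j)>T$. Then $j\le\epsilon_0T$, so $g=\gamma_j$ satisfies
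$$g\in\mathcal B,\qquad|g|\ge T-R_0,\qquad|\gamma|\ge|g|+|g^{-1}\gamma|-2R_0.$$

By Patterson's construction, $\mu$ is a weak limit, as $t\downarrow\delta$, of the normalisations of $\sum_\gamma\mathsf h(|\gamma|)e^{-t|\gamma|}\mathcal D_{\gamma o}$, where $\mathcal D$ denotes a Dirac mass. The total masses tend to infinity. The function $\mathsf h$ is non-decreasing, and $\mathsf h(a+b)\le C_\kappa e^{\kappa a}\mathsf h(b)$ for every $\kappa>0$. Summing first over $g^{-1}\gamma$ gives
$$\mu(U_T)\le C_\kappa'\sum_{g\in\mathcal B,\ |g|\ge T-R_0}e^{-(\delta-\kappa)|g|}.$$
Take $\kappa<\delta-s_1$. ∎

Call the elements of $\Gamma\setminus\mathcal E$ *generic*. By Lemma 2.2, $N$ is bounded on $\Gamma_{K'}$. Hence
$$\sum_{h\in\Gamma_{K'}}e^{-s_1|h|}<\infty.\tag{3.1}$$
Let $Z_n\subset S\Omega/\Gamma$ be the set of $v$ with $\pi g^tv\notin\Gamma K'$ for $0\le t\le n$.

**Proof of Theorem A(i).** By Lemma 3.1(b) and (H3), almost every geodesic meets $\Gamma K'$ at arbitrarily large positive and negative times. So almost every $v\in Z_n$ has a lift tangent to a segment from $K'$ to $hK'$, where $h\in\Gamma_{K'}$ and $|h|\ge n-2R_1$. For a given $h$, such vectors have measure $O((1+|h|)e^{-\delta|h|})$, by (H1) and (2.3). Thus (3.1) gives
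$$m_\Gamma(Z_n)\le Ce^{-cn}.\tag{3.2}$$
The complement of $Z_0$ is compact, and $d(\pi v,\Gamma o)>n+R_1$ implies $v\in Z_n$. ∎

## 4. A random walk

**Lemma 4.1.** *There are open sets $X_0,Y_0\subset\bar\Omega$ with disjoint closures, and a finite set $\mathcal H\subset\Gamma$, with the following property. Whenever $\eta,\xi\in\Lambda$ and $(\eta\xi)$ meets $\bar B(o,R_1+1)$, some $h\in\mathcal H$ satisfies $(h\eta,h\xi)\in Y_0\times X_0$.*

*Proof.* These pairs form a compact set. Cover it by finitely many open products $U_j\times U_j'$, where $\bar U_j$ and $\bar U_j'$ are disjoint and their union misses a point of $\Lambda$. By (H4), choose $h_j$ so that the sets $h_j(\bar U_j\cup\bar U_j')$ are pairwise disjoint. Put $Y_0=\bigcup h_jU_j$ and $X_0=\bigcup h_jU_j'$. ∎

Choose an open set $Y_1\supset\bar Y_0$ with $\bar Y_1\cap\bar X_0=\emptyset$, and put $Y=\Lambda\cap\bar Y_1$. Choose a Lipschitz function $\phi:\Lambda\to[0,1]$, equal to $1$ on $\Lambda\cap X_0$, whose support $X$ misses $\bar Y_1$. Put $\nu=\phi\mu/\mu(\phi)$. The function $q$ is bounded and Lipschitz on $Y\times X$.

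Fix $\xi_0\in X$ and $\eta_0\in Y$. For $w\in\Gamma$ with $wY\subset Y$, define the cocycle
$$\tau(w,\eta)=\sigma(w,\eta)+q(w\eta,\xi_0)-q(\eta,\xi_0)\qquad(\eta\in Y).$$
For a large number $L$, let
$$\mathcal G=\{\gamma:|\gamma|\ge L,\ \gamma^{-1}o\in Y_0\},\qquad\mathcal S=\{\gamma\in\mathcal G:\gamma X\subset X\}.$$
By (H2), there is $R_2$ independent of $L$ such that $\gamma X\subset\mathcal O_{R_2}(\gamma)$ for $\gamma\in\mathcal G$.

By (H4), as $\gamma\to\infty$ in $\mathcal S$, the points $\gamma o$ accumulate only on $X$. Hence the sets $\gamma^{-1}Y$ accumulate only on $\bar Y_0$, and the rays from $\gamma o$ to $Y$ eventually pass within a fixed distance of $o$. Using Lemma 2.1(a), fix $L$ so large that every $\gamma\in\mathcal S$ has these properties:

* $\gamma:X\to X$ and $\gamma^{-1}:Y\to Y$ are $\frac12$-Lipschitz;
* $1\le\tau(\gamma^{-1},\cdot)\le|\gamma|+C$ on $Y$.

Put $n_T(\xi)=\#\{\gamma\in\mathcal G:|\gamma|\le T,\ \gamma^{-1}\xi\in X_0\}$. We claim that
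$$\mu\{n_T\le cT\}\le Ce^{-cT}.\tag{4.1}$$
Suppose that $\xi\in\Lambda$ and $gK$ meets $[o,\xi)$. As $|g|\to\infty$, the pairs $(g^{-1}o,g^{-1}\xi)$ accumulate only on the compact set of pairs in Lemma 4.1. So, once $|g|$ exceeds a constant, some $\gamma\in g\mathcal H^{-1}$ lies in $\mathcal G$ and satisfies $\gamma^{-1}\xi\in X_0$. The assignment $g\mapsto\gamma$ has bounded multiplicity and changes $|g|$ by a bounded amount. Lemma 3.1(b) now gives (4.1).

**Proposition 4.2.** *Let $f\ge0$ be Lipschitz on $\Lambda$ and vanish outside $X$. There are weights $p_f(\gamma)\ge0$ with*
$$f\mu=\sum_{\gamma\in\mathcal S}p_f(\gamma)\,\gamma_*\nu,\qquad\sum_{|\gamma|>T}p_f(\gamma)\le Ce^{-cT}\|f\|.$$

*Proof.* Assume $\|f\|\le1$. List $\mathcal G$ as $\gamma_1,\gamma_2,\dots$ with $|\gamma_k|$ non-decreasing. For $k\ge1$ put $X_k=\gamma_kX$, and define $\phi_k:\Lambda\to[0,1]$ by
$$\phi_k(\gamma_k\zeta)=\phi(\zeta)\,e^{\delta(\sigma(\gamma_k,\zeta)-|\gamma_k|)}.$$
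Then $\phi_k\mu$ is a multiple of $(\gamma_k)_*\nu$. The function $\zeta\mapsto e^{-2|\gamma_k|}\|\gamma_k\cdot E_\zeta\|_o$ is $1$-Lipschitz, and is at least $e^{-4R_2}$ on $X$. So the functions $\phi_k\circ\gamma_k$ are uniformly Lipschitz on $\Lambda$.

For a small $\kappa>0$, define
$$f_0=f,\qquad t_k=\kappa\min_{X_k}f_{k-1},\qquad f_k=f_{k-1}-t_k\phi_k.$$
Then $(1-\kappa)f_{k-1}\le f_k\le f_{k-1}$, and $f_k=f_{k-1}$ outside $X_k$. If $t_k>0$, then $f>0$ on $X_k$, so $\gamma_k\in\mathcal S$.

Fix $k$. Let $j_1>\dots>j_n$ be the indices $j<k$ for which $X_j$ meets $X_k$. By (2.4), $X_k\subset\mathcal O_{5R_2}(\gamma_{j_i})$ for all $i$. Lemma 2.1(b), with $h_0=e$ and then with $h_0=\gamma_{j_i}$, bounds the oscillations:
$$\operatorname{osc}_{X_k}f\le C\theta^n,\qquad\operatorname{osc}_{X_k}\phi_{j_i}\le C\theta^i.$$
Take $\zeta\in X_{j_i}\cap X_k$. During steps $j_i,\dots,k-1$, the value at $\zeta$ changes at most $i$ times. Hence
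$$t_{j_i}\le\kappa f_{j_i-1}(\zeta)\le\kappa(1-\kappa)^{-i}\max_{X_k}f_{k-1}.$$
Choose $\kappa$ so that $C\kappa\sum_{i\ge1}(\theta/(1-\kappa))^i\le\frac12$. Then $\operatorname{osc}_{X_k}f_{k-1}\le C\theta^n+\frac12\max_{X_k}f_{k-1}$. Equivalently,
$$\min_{X_k}f_{k-1}\ge\tfrac12\max_{X_k}f_{k-1}-C\theta^n.$$

Now fix $\xi\in\Lambda$, and let $k$ be the $(l+1)$-st index with $\gamma_k^{-1}\xi\in X_0$. Then $n\ge l$ and $\phi_k(\xi)\ge e^{-2\delta R_2}$. Therefore
$$f_k(\xi)\le\big(1-\tfrac12\kappa e^{-2\delta R_2}\big)f_{k-1}(\xi)+C\theta^l.$$
So after all $\gamma_k$ with $|\gamma_k|\le T$ have been used, the remainder at $\xi$ is at most $Ce^{-cn_T(\xi)}$. By (4.1), its integral is $O(e^{-cT})$. This proves both assertions. ∎

Taking $f=\phi/\mu(\phi)$ gives a probability measure $p$ on $\mathcal S$ with
$$\nu=\sum_\gamma p(\gamma)\gamma_*\nu,\qquad\sum_\gamma p(\gamma)e^{c|\gamma|}<\infty.\tag{4.2}$$
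The moment concerns displacement in $\Omega$, not word length. The sets $\gamma X$ may overlap.

## 5. The spectral estimate

The *letters* are the elements $a=\gamma^{-1}$ with $p(\gamma)>0$, with probabilities $p_a=p(\gamma)$. A word $w=a_1\cdots a_k$ has probability $p_w=\prod p_{a_i}$. The maps $w:Y\to Y$ and $w^{-1}:X\to X$ are $2^{-k}$-Lipschitz.

Let $\check\nu$ be the law of $\lim a_1\cdots a_k\eta_0$ for independent random letters, and let $Y_\infty$ be its support. For each $k$, the sets $wY_\infty$ with $w$ of length $k$ have dense union in $Y_\infty$. By (4.2), the sets $w^{-1}X$ likewise have dense union in $X$.

On $\operatorname{Lip}(Y)$ define
$$L_zf(\eta)=\sum_ap_ae^{-z\tau(a,\eta)}f(a\eta).$$
For $\eta,\eta'\in Y$ and $\xi,\xi'\in X$, put
$$[\eta,\eta';\xi,\xi']=q(\eta,\xi)-q(\eta',\xi)-q(\eta,\xi')+q(\eta',\xi').$$
Let $\Delta(\eta,\eta')=\sup_{\xi,\xi'\in X}|[\eta,\eta';\xi,\xi']|$. This is a pseudometric on $Y$, and $\Delta\le C\varrho$. By (2.2), $\tau(w,\eta)=\sigma(w^{-1},\xi_0)+q(\eta,w^{-1}\xi_0)-q(\eta,\xi_0)$. Hence
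$$\tau(w,\eta)-\tau(w,\eta')=[\eta,\eta';w^{-1}\xi_0,\xi_0].\tag{5.1}$$
In particular, every $\tau(w,\cdot)$ is $1$-Lipschitz for $\Delta$.

### Non-integrability on every cylinder

**Lemma 5.1.** *There are numbers $r(w)>0$ with $r(\emptyset)=1$, constants $0<c_1\le1\le C_1$ and $\epsilon_1>0$, and finitely many points $\eta_i\in Y_\infty$, $\xi_j\in X$ ($i,j\ge1$), such that for all words $w,w'$:*

*(a) $\Delta(w\eta,w\eta')\le C_1r(w)\min\{1,\Delta(\eta,\eta')\}$ for $\eta,\eta'\in Y$.*

*(b) There are indices $i,i',j,j'$ such that $|[w\eta,w\eta';\xi,\xi']|\ge c_1r(w)$ whenever $\eta,\eta'\in Y$ and $\xi,\xi'\in X$ are within $\epsilon_1$ of $\eta_i,\eta_{i'},\xi_j,\xi_{j'}$ respectively.*

*(c) $r(ww')\le C_1r(w)r(w')$ and $r(w)\le C_1e^{8|w'|}r(ww')$. If $w$ has $k$ letters, then $r(w)\le C_12^{-k}$.*

*Proof.* Let $W=\operatorname{span}\{E_\xi:\xi\in\Lambda\}$. The $E_\xi$ with $\xi\in X$ span $W$, because by (H4) any finite subset of $\Lambda$ can be moved into $X$.

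The $E_\eta$ with $\eta\in Y_\infty$ also span $W$. Their span $W'$ is mapped into itself by each letter. By finite dimensionality it is invariant under the group $\Gamma'$ that the letters generate. Each $\xi\in X$ is a limit of sets $w_k^{-1}X$, with $w_k$ of length $k$. By (H4), $w_k^{-1}o\to\xi$. So the limit set of $\Gamma'$ contains the infinite set $X$. By (H4) again, the closed invariant set $\{\xi:E_\xi\in W'\}$ contains $X$. Thus $W'=W$.

Let $\bar W$ be the quotient of $W$ by the kernel of the trace form, with a Euclidean norm. Let $e_\xi$ be the image of $E_\xi$. The Gram matrix of two distinct points is invertible, so $\dim\bar W\ge2$. The trace form induces a non-degenerate form $\langle\,,\rangle$ on $\bigwedge^2\bar W$, and
$$e^{2[\eta,\eta';\xi,\xi']}-1=\frac{\langle e_\eta\wedge e_{\eta'},e_\xi\wedge e_{\xi'}\rangle}{Q(\eta',\xi)Q(\eta,\xi')}.$$
Since $q$ is bounded on $Y\times X$, we get $\Delta(\eta,\eta')\asymp|e_\eta\wedge e_{\eta'}|$. Since $\sigma(w,\eta)=\tau(w,\eta_0)+O(1)$, we also get
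$$|[w\eta,w\eta';\xi,\xi']|\asymp e^{-4\tau(w,\eta_0)}\big|\langle(\wedge^2w)(e_\eta\wedge e_{\eta'}),e_\xi\wedge e_{\xi'}\rangle\big|.$$

Define $r(w)=e^{-4\tau(w,\eta_0)}\|\wedge^2w\|$, using the operator norm on $\bigwedge^2\bar W$. This gives (a).

Choose $\eta_i\in Y_\infty$ and $\xi_j\in X$ so that $(e_{\eta_i})$ and $(e_{\xi_j})$ are bases of $\bar W$. Some coefficient of $\wedge^2w$ in the resulting bases has modulus at least $c\|\wedge^2w\|$. Moving the four points by $\epsilon_1$ changes it by $O(\epsilon_1\|\wedge^2w\|)$. This gives (b).

The first two bounds in (c) follow from
$$\tau(ww',\eta_0)=\tau(w,\eta_0)+\tau(w',\eta_0)+O(1),$$
together with $\tau(w',\eta_0)\le|w'|+C$ and $\|\wedge^2w'^{-1}\|\le Ce^{4|w'|}$. The last follows from (b) and $\Delta\le C\varrho$. ∎

Put $\lambda=c_1/(128C_1)$. Fix a large integer $l$, and call the words of length $l$ *blocks*. By Lemma 5.1 and the density statements above, we can choose $l$ and a finite set $\mathcal F$ of blocks such that:

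* **(B1)** For every block $a$ and word $w$, we have $r(aw),r(wa)\le\frac12r(w)$. Every block is $\lambda$-Lipschitz for $\Delta$.
* **(B2)** For every word $w$ there are $a,a',u,u'\in\mathcal F$ such that $|[\eta,\eta';a^{-1}\xi_0,a'^{-1}\xi_0]|\ge c_1r(w)$ for all $\eta\in wuY$ and $\eta'\in wu'Y$.

Let $p_0=\min_{a\in\mathcal F}p_a$. Fix a real $b$ with $|b|\ge2$, and put $M=L_{ib}^l$. In the next two statements, $a$ ranges over blocks. Define
$$\|f\|_{[w]}=\max\Big\{\sup_{wY}|f|,\ \frac{\operatorname{Lip}_\Delta(f|_{wY})}{4|b|}\Big\}.$$
Clearly $\|f\|_{[ww']}\le\|f\|_{[w]}$. Call $w$ *small* if $C_1|b|r(w)\le1$. The empty word is not small.

**Lemma 5.2.** *Let $f$ be $\Delta$-Lipschitz, and put $S^2=\sum_ap_a\|f\|_{[aw]}^2$. Then $\|Mf\|_{[w]}\le S$.*

*For every $\epsilon>0$ there is $\kappa>0$, independent of $b,f,w$, with the following property. If $w$ is small and $|b|r(w)\ge\epsilon$, then some $u\in\mathcal F$ satisfies $\|Mf\|_{[wu]}^2\le(1-\kappa)S^2$.*

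*Proof.* We may assume $S=1$. Write $N_a=\|f\|_{[aw]}$ and $z_a(\eta)=e^{-ib\tau(a,\eta)}f(a\eta)$. On $wY$ we have $|Mf|\le\sum p_aN_a\le1$. By (5.1) and (B1),
$$\frac{\operatorname{Lip}_\Delta(Mf|_{wY})}{4|b|}\le\Big(\frac14+\lambda\Big)\sum p_aN_a\le\frac12.$$
This proves the first assertion. For the second, with $\kappa\le\frac34$, only the supremum needs to be improved.

Take $a,a',u,u'$ from (B2). Suppose that $|Mf|^2>1-\kappa$ at some $\eta\in wuY$ and at some $\eta'\in wu'Y$. At both points, summing over all blocks $e$,
$$\sum_ep_e(N_e^2-|z_e|^2)+\sum_ep_e|z_e-Mf|^2=1-|Mf|^2<\kappa.$$
All terms are non-negative. Put $\kappa'=\sqrt{\kappa/p_0}$. For small $\kappa$ and $e\in\{a,a'\}$, it follows that
$$|z_e-Mf|\le\kappa',\qquad|z_e|\ge\tfrac12,\qquad N_e\le2.$$
So $|z_a/z_{a'}-1|\le4\kappa'$ at both points.

Put $t=|b|r(w)$. For $e\in\{a,a'\}$ we have $|f(e\eta)-f(e\eta')|\le8\lambda C_1t$. Hence $|f(e\eta)/f(e\eta')-1|\le16\lambda C_1t$.

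Let $\Theta=b[\eta,\eta';a^{-1}\xi_0,a'^{-1}\xi_0]$. By (5.1),
$$e^{-i\Theta}=\frac{z_a(\eta)}{z_{a'}(\eta)}\cdot\frac{z_{a'}(\eta')}{z_a(\eta')}\cdot\frac{f(a\eta')}{f(a\eta)}\cdot\frac{f(a'\eta)}{f(a'\eta')}.$$
We have $|\arg z|\le2|z-1|$ when $|z-1|<1$. So $\Theta$ is within $16\kappa'+64\lambda C_1t=16\kappa'+c_1t/2$ of $2\pi\mathbb Z$. On the other hand, $c_1t\le|\Theta|\le C_1t\le1$. This is a contradiction once $16\kappa'<c_1\epsilon/2$. ∎

**Proposition 5.3.** *Let $n=\lceil\log|b|\rceil$ and $\|f\|_{[\emptyset]}\le1$. Then $\int|M^nf|^2d\check\nu\le C|b|^{-c}$.*

*Proof.* Let $\omega=(\omega_1,\omega_2,\dots)$ be independent random blocks, and let $\mathsf S$ be the shift. For $k\ge0$, let $j(k)$ be the least $j>k$ such that $\omega_{k+1}\cdots\omega_j$ is small. Call this word $W_k$. By (B1),
$$j(k)\le j(k+1),\qquad j(k)\le k+Cn.$$

Let $R$ be a large constant, to be chosen, and put $\epsilon=C_1^{-2}e^{-8R}$. Call $k$ *useful* if $j(k)<j(k+1)$ and $|b|r(W_k)\ge\epsilon$. The first condition says that $W_k$ without its first block is not small. So usefulness depends only on $W_k$. Let $\mathsf U$ be the number of useful $k\in[1,n]$.

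*Step 1: many indices are useful.* Suppose that $k<k'$ and $j(k)=j(k')=j$. By (B1) and Lemma 5.1(c),
$$r(W_{k'})<r(\omega_{k+1}\cdots\omega_{j-1})\le2^{k-k'}C_1e^{8|\omega_j|}r(W_{k'}).$$
So the fibre $\{k:j(k)=j\}$, which is an interval, has at most $C_2(1+|\omega_j|)$ elements. If $|\omega_j|\le R$, its largest element $k$ is useful. This follows from Lemma 5.1(c), because $W_k$ without its last block is not small.

The fibres meeting $[1,n]$ have $j\le C_3n$. All but at most one of them have their largest element in $[1,n]$. Therefore
$$n\le C_2(1+R)(\mathsf U+1)+\sum_{j\le C_3n}V_j,\qquad V_j=C_2(1+|\omega_j|)\mathbf 1_{|\omega_j|>R}.$$
The constants $C_2,C_3$ do not depend on $R$ or $b$. By (4.2) and dominated convergence, we can fix $t>0$ and then $R$ so that $\mathbb Ee^{tV_1}\le e^{t/(4C_3)}$. Markov's inequality gives $\mathbb P(\sum V_j>n/2)\le e^{-tn/4}$. Hence
$$\mathbb P(\mathsf U<cn)\le Ce^{-cn}.\tag{5.2}$$

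*Step 2: iteration.* Let $\kappa$ correspond to $\epsilon$ in Lemma 5.2. Put $f_k=M^kf$ and
$$U_k(\omega)=\|f_k\|^2_{[\omega_1\cdots\omega_{j(1)}]}.$$
Then $U_k(a\omega)=\|f_k\|^2_{[aW_0(\omega)]}$.

For each $k\ge1$ and each small $w$ with $|b|r(w)\ge\epsilon$, let $u_k(w)\in\mathcal F$ be a block given by Lemma 5.2 for $f_{k-1}$. This choice is not random. Put $\chi_k(\omega)=1-\kappa$ if $0$ is useful and $\omega_{j(0)+1}=u_k(W_0)$. Otherwise put $\chi_k(\omega)=1$.

The word $\omega_1\cdots\omega_{j(1)}$ begins with $W_0$. If $0$ is useful, it begins with $W_0\omega_{j(0)+1}$. So Lemma 5.2 gives
$$U_k(\omega)\le\chi_k(\omega)\sum_ap_aU_{k-1}(a\omega).$$
Iterating, and using $U_0\le1$, we obtain
$$\int|f_n|^2d\check\nu\le\mathbb EU_n\le\mathbb E\,\Pi,\qquad\Pi=\prod_{k=1}^n\chi_k\circ\mathsf S^k.$$

For each $j$, there is at most one useful $k\in[1,n]$ with $j(k)=j$. Its existence, its value and the block $u_k(W_k)$ are determined by $\omega_1,\dots,\omega_j$. Conditionally on these, $\omega_{j+1}=u_k(W_k)$ with probability at least $p_0$. Successive conditioning gives $\mathbb E[\Pi\,(1-\kappa p_0)^{-\mathsf U}]\le1$. Together with (5.2) and $\Pi\le1$, this yields $\mathbb E\Pi\le Ce^{-cn}$. ∎

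We now return to letters. Put $\bar\tau=\sum_ap_a\int\tau(a,\cdot)\,d\check\nu\ge1$.

**Proposition 5.4.** *For some $\epsilon_2>0$, the operator $(1-L_z)^{-1}$ on $\operatorname{Lip}(Y)$ is meromorphic near the strip $|\operatorname{Re}z|\le\epsilon_2$. Its only pole there is a simple pole at $0$, with residue $f\mapsto\check\nu(f)/\bar\tau$. Its norm grows at most polynomially in $|\operatorname{Im}z|$.*

*Proof.* By (4.2), $L_z$ is holomorphic on a strip about $i\mathbb R$. By (5.1) and contraction, for all real $b$,
$$\operatorname{Lip}(L_{ib}^kf)\le C|b|\,\|f\|_\infty+2^{-k}\operatorname{Lip}f,\qquad\|L_0^kf-\check\nu(f)\|\le C2^{-k}\operatorname{Lip}f.\tag{5.3}$$

*High frequencies.* For $|b|\ge2$ use the norm $\|f\|_{(b)}=\|f\|_\infty+\operatorname{Lip}f/|b|$. The powers of $L_{ib}$ are uniformly bounded in this norm. Let $\|f\|_{(b)}\le1$ and $k=\lceil2\log_2|b|\rceil$. Then $L_{ib}^kf$ is uniformly within $O(1/|b|)$ of
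$$\tilde f(\eta)=\sum_{w\text{ of length }k}p_we^{-ib\tau(w,\eta)}f(w\eta_0),$$
and $\|\tilde f\|_{[\emptyset]}\le1$ by (5.1). By Proposition 5.3, the function $h=L_{ib}^{ln+k}f$ satisfies $\check\nu(|h|)\le C|b|^{-c}$. By (5.3),
$$|L_{ib}^kh|\le L_0^k|h|\le C|b|^{-c}.$$
One more application of (5.3) gives $\|L_{ib}^{ln+3k}\|_{(b)}\le C|b|^{-c}$.

Thus, for some $n'=O(\log|b|)$, the subharmonic function $z\mapsto\log\|L_z^{n'}\|_{(b)}$ is at most $C\log|b|$ on a disc of small fixed radius about $ib$. On the vertical diameter it is at most $C-c\log|b|$. Apply the two-constants theorem on each half-disc. For large $|b|$ it gives $\|L_{x+ib}^{n'}\|_{(b)}\le\frac12$ whenever $|x|\le\epsilon_2$, with $\epsilon_2$ independent of $b$. The Neumann series now gives the polynomial bound.

*Non-zero frequencies.* By (5.3), Arzelà–Ascoli and Hennion's theorem [H], $L_{ib}$ has essential spectral radius at most $\frac12$. So $1-L_{ib}$ is invertible unless $L_{ib}f=f$ for some $f$ with $\|f\|_\infty=1$.

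In that case $|f|\le L_0^k|f|\to\check\nu(|f|)$, so $|f|=1$ on $Y_\infty$. Equality in the triangle inequality gives $e^{-ib\tau(a,\eta)}f(a\eta)=f(\eta)$ for all letters $a$ and all $\eta\in Y_\infty$. Hence $L_{ijb}^k(f^j)=f^j$ on $Y_\infty$ for all $j,k\ge1$. If $b\ne0$, this contradicts the high-frequency estimate for large $j$.

*Near zero.* By (5.3), $1$ is a simple isolated eigenvalue of $L_0$, with projection $f\mapsto\check\nu(f)$. The perturbed eigenvalue is $1-\bar\tau z+O(z^2)$. This gives the pole and its residue. By compactness, shrinking $\epsilon_2$ excludes all other poles. ∎

## 6. Exponential mixing

For bounded functions on $Y\times\mathbb R$, put
$$\mathsf Ph(\eta,t)=\sum_ap_a\,h(a\eta,t-\tau(a,\eta)).$$
Write $\mathsf R=\sum_{k\ge0}\mathsf P^k$ and $I(h)=\bar\tau^{-1}\int h\,d\check\nu\,dt$.

**Lemma 6.1.** *If $h$ is Lipschitz and supported in $Y\times[-1,1]$, then*
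$$|\mathsf Rh(\eta,t)-I(h)|\le C\min\{\|h\|_\infty,\ e^{-ct}\|h\|\}.$$

*Proof.* The first bound holds because $\tau\ge1$. It also holds for functions supported in $Y\times[-2,2]$.

For the second bound, assume $t\ge0$ and $\|h\|\le1$. Mollify $h$ in the time variable at scale $\epsilon\le1$, obtaining $h_\epsilon$. By the first bound, this changes the left side by $O(\epsilon)$.

Let $\hat h_z=\int e^{-zt}h_\epsilon(\cdot,t)\,dt$. For every $J$, we have $\|\hat h_z\|\le C_J\epsilon^{-J}(1+|z|)^{-J}$ on the strip of Proposition 5.4. The Laplace transform turns $\mathsf P$ into $L_z$. So
$$\mathsf Rh_\epsilon(\cdot,t)=\frac1{2\pi i}\int_{\operatorname{Re}z=\epsilon_2}e^{zt}(1-L_z)^{-1}\hat h_z\,dz.$$
Fix a large $J$ and move the contour to $\operatorname{Re}z=-\epsilon_2$. The result is $I(h_\epsilon)+O(\epsilon^{-J}e^{-\epsilon_2t})$. Take $\epsilon=e^{-\epsilon_2t/(J+1)}$. ∎

Fix a $\Gamma$-invariant function $G$ with $\|G\|\le1$. For $\eta\in Y$, put
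$$H(\eta,t)=\int G\big(\eta,\xi,t+q(\eta,\xi_0)\big)\,d\nu(\xi).$$

**Lemma 6.2.** *There is a number $\mathsf l(G)$, with $|\mathsf l(G)|\le1$, such that $H(\eta,t)=\mathsf l(G)+O(e^{-ct})$ uniformly in $\eta$ and $G$.*

*Proof.* Invariance of $G$ and (4.2) give $H=\mathsf PH$.

Next, $H$ is uniformly Lipschitz on $Y\times[0,\infty)$. To see this, take $v=(\eta,\xi,s)$ and $v'=(\eta',\xi,s')$, with $\eta,\eta'\in Y$, $\xi\in X$, $s\ge-C$ and $|s-s'|\le C$. Then $d(o,\pi v)\le s+C$, so by (2.1)
$$\|A_v-A_{v'}\|_{\pi v}\le Ce^{2s}\|e^{-2s}E_\eta-e^{-2s'}E_{\eta'}\|_o.$$
Also $B_{v'}=e^{2(s'-s)}Q(\eta,\xi)Q(\eta',\xi)^{-1}B_v$. Hence $D(v,v')\le C(\varrho(\eta,\eta')+|s-s'|)$.

Put $H_+=\min(1,\max(t,0))\,H$ and $h=H_+-\mathsf PH_+$. Then $\|h\|\le C$, and $h=0$ for $t\le0$. For $t\ge1$ we have $h=\mathsf P(H-H_+)$, so $|h(\eta,t)|\le Ce^{-ct}$ by (4.2). Since $\mathsf P^kH_+(\cdot,t)=0$ for $k\ge t$, we have $H_+=\mathsf Rh$.

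Using tent functions, write $h=\sum_{j\ge0}h_j$ with $h_j$ supported in $Y\times[j-1,j+1]$. Lemma 6.1 gives
$$|H_+(\eta,t)-I(h)|\le C\sum_{j\ge0}\min\{e^{-cj},e^{-c(t-j)}\}\le Ce^{-ct/2}.$$
Take $\mathsf l(G)=I(h)$. ∎

**Lemma 6.3.** *If $\psi$ is Lipschitz on $\mathcal N$ and supported in a fixed compact subset of $Y\times X\times\mathbb R$, then*
$$\int\psi\cdot G\circ g^t\,dm=\mathsf l(G)\,m(\psi)+O(e^{-ct}\|\psi\|).$$

*Proof.* We may assume $\psi\ge0$. Fix $\eta$ and $s$, and apply Proposition 4.2 to $f(\xi)=\psi(\eta,\xi,s)e^{-\delta q(\eta,\xi)}$. By invariance of $G$,
$$\int f(\xi)G(\eta,\xi,s+t)\,d\mu(\xi)=\sum_{\gamma\in\mathcal S}p_f(\gamma)H(\gamma^{-1}\eta,t_\gamma),$$
where $t_\gamma\ge t-|\gamma|-C$. Use Lemma 6.2 for $|\gamma|\le t/2$, and the tail bound for the other terms. The sum is $\mathsf l(G)\mu(f)+O(e^{-ct}\|\psi\|)$. Now integrate in $\eta$ and $s$. ∎

**Proof of Theorem A(ii).** By Lemma 4.1, there is a Lipschitz function $\psi\ge0$ on $\mathcal N$, compactly supported in $Y\times X\times\mathbb R$, with $\bar\psi\ge1$ on the vectors based in $\Gamma\bar B(o,R_1+1)$. Put $\psi_*=\psi/\max(1,\bar\psi)$ and $\chi=\bar\psi_*=\min(1,\bar\psi)$.

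For invariant $F$ with $\|F\|\le1$, set
$$\psi_k=\psi_*\cdot(F\circ g^{-k})\prod_{j=1}^k(1-\chi\circ g^{-j}).$$
Telescoping shows that $F-\sum_{k=0}^n\bar\psi_k\circ g^k=F\prod_{j=0}^n(1-\chi\circ g^j)$. Thus, on $\mathcal N/\Gamma$,
$$F=\sum_{k=0}^n\bar\psi_k\circ g^k+O(\mathbf 1_{Z_n}),\qquad\|\psi_k\|\le Ce^{Ck}.\tag{6.1}$$
Apply Lemma 6.3 to $\psi_k$ at time $t-k$, and use (3.2). This gives
$$\int F\cdot G\circ g^t\,dm_\Gamma=\mathsf l(G)\,m_\Gamma(F)+O(e^{Cn-ct}+e^{-cn}).$$
Take $n=\lfloor\epsilon t\rfloor$ with $\epsilon$ small. The case $F=1$ shows that $\mathsf l(G)=\bar m(G)$. ∎

## 7. Counting

Let $\xi_\gamma$ be the endpoint of the ray from $o$ through $\gamma o$, chosen arbitrarily if $\gamma o=o$. Put $\eta_\gamma=\xi_{\gamma^{-1}}$.

**Lemma 7.1.** *There is $c>0$ such that, for all $R,c_0>0$ and all generic $\gamma$:*

*(a) $\operatorname{diam}\mathcal O_R(\gamma)=O_R(e^{-c|\gamma|})$.*

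*(b) If $Q(\xi,\eta_\gamma)\ge c_0$, then both $\varrho(\gamma\xi,\xi_\gamma)$ and $\sigma(\gamma,\xi)-|\gamma|-q(\xi,\eta_\gamma)$ are $O_{c_0}(e^{-c|\gamma|})$.*

*Proof.* By Lemma 2.2, all but $O_R(1)$ of the elements $h$ counted by $N(\gamma)$ satisfy $\mathcal O_R(\gamma)\subset\mathcal O_{R_0+1}(h)$. Lemma 2.1(b) gives (a).

The pairs $(z,\xi)$ with $z\in[o,\eta]$ and $Q(\xi,\eta)\ge c_0$ for some $\eta$ form a compact set off the diagonal. So by (H2), the ray $[\gamma^{-1}o,\xi)$ passes within some $R(c_0)$ of $o$. Thus $\gamma\xi\in\mathcal O_R(\gamma)$, and (a) gives the first estimate in (b).

Since $\sigma(\gamma,\eta_\gamma)=-|\gamma|$, equation (2.2) gives
$$\sigma(\gamma,\xi)-|\gamma|-q(\xi,\eta_\gamma)=-q(\gamma\xi,\gamma\eta_\gamma).$$
The geodesic from $\gamma\eta_\gamma$ to $\xi_\gamma$ passes through $o$, so $Q(\xi_\gamma,\gamma\eta_\gamma)=1$. The second estimate follows from the first. ∎

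**Proposition 7.2.** *There is $c>0$ such that, for real Lipschitz functions $f,u$ on $\partial\Omega\times\partial\Omega$,*
$$\sum_{|\gamma|+u(\eta_\gamma,\xi_\gamma)\le T}f(\eta_\gamma,\xi_\gamma)=\frac{e^{\delta T}}{\delta\|m_\Gamma\|}\int fe^{-\delta u}\,d(\mu\otimes\mu)+O_u\big(e^{(\delta-c)T}\|f\|\big).$$

*Proof.* First take $u=0$ and $f(\eta,\xi)=f_1(\xi)f_2(\eta)$, with $f_i\ge0$ and $\|f_i\|\le1$.

Normalise $(Q-c_0)_+$, for a small $c_0>0$, to obtain a Lipschitz kernel $k\ge0$ supported in $\{Q\ge c_0\}$ with
$$\int k(\eta,\xi)e^{-\delta q(\eta,\xi)}\,d\mu(\eta)=1\quad\text{for every }\xi\in\partial\Omega.$$
Let $\varphi$ be the even tent function of integral $1$ supported in $[-\epsilon,\epsilon]$, where $\epsilon\le1$. Define
$$F_1(\eta,\xi,s)=f_1(\xi)k(\eta,\xi)\varphi(s-q(\eta,\xi)),\qquad F_2(\eta,\xi,s)=f_2(\eta)k(\xi,\eta)\varphi(s).$$
These are supported in a fixed compact set, with $m(F_i)=\mu(f_i)$ and $\|F_i\|\le C\epsilon^{-2}$. Put $I_\gamma(t)=\int F_1(v)F_2(\gamma^{-1}g^tv)\,dm(v)$. Mixing for $\bar F_1,\bar F_2$ gives
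$$\sum_\gamma I_\gamma(t)=\frac{\mu(f_1)\mu(f_2)}{\|m_\Gamma\|}+O(\epsilon^{-4}e^{-ct})\qquad(t\ge0).$$

Where the integrand of $I_\gamma(t)$ is non-zero, we have $|\gamma|=t+O(1)$, $\xi\in\mathcal O_R(\gamma)$ and $\gamma^{-1}\eta\in\mathcal O_R(\gamma^{-1})$, for a fixed $R$. In particular $I_\gamma=O(\epsilon^{-2}e^{-\delta|\gamma|})$, by (2.3).

In the variables $\eta$, $\xi'=\gamma^{-1}\xi$ and $s'=s-q(\eta,\xi)$, the integrand with respect to $d\mu\,d\mu\,ds'$ is
$$\begin{aligned}&f_1(\gamma\xi')f_2(\gamma^{-1}\eta)\,k(\eta,\gamma\xi')\,k(\xi',\gamma^{-1}\eta)\,e^{-\delta q(\eta,\gamma\xi')-\delta\sigma(\gamma,\xi')}\\&\qquad\times\varphi(s')\,\varphi\big(s'+t+q(\eta,\gamma\xi')-\sigma(\gamma^{-1},\eta)\big).\end{aligned}$$
For large generic $\gamma$, Lemma 7.1(a) shows that it is supported where $Q(\eta,\xi_\gamma)\ge c_0/2$ and $Q(\xi',\eta_\gamma)\ge c_0/2$. On this region, Lemma 7.1(b) lets us replace

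* $\gamma\xi'$ by $\xi_\gamma$, and $\sigma(\gamma,\xi')$ by $|\gamma|+q(\xi',\eta_\gamma)$;
* $\gamma^{-1}\eta$ by $\eta_\gamma$, and $\sigma(\gamma^{-1},\eta)$ by $|\gamma|+q(\eta,\xi_\gamma)$.

The new integrand is supported in the same region. By the normalisation of $k$,
$$I_\gamma(t)=e^{-\delta|\gamma|}\Big(f(\eta_\gamma,\xi_\gamma)(\varphi*\varphi)(t-|\gamma|)+O(\epsilon^{-4}e^{-c|\gamma|})\Big).$$
Sum over $|\gamma|=t+O(1)$, using Lemma 3.1(a) for the non-generic elements. We get
$$\sum_\gamma e^{-\delta|\gamma|}f(\eta_\gamma,\xi_\gamma)(\varphi*\varphi)(t-|\gamma|)=\frac{\mu(f_1)\mu(f_2)}{\|m_\Gamma\|}+O(\epsilon^{-4}e^{-ct}).$$
Multiply by $e^{\delta t}$ and integrate over $[0,T\pm2\epsilon]$. This bounds the sum over $|\gamma|\le T$ from both sides, with error $O(\epsilon e^{\delta T}+\epsilon^{-4}e^{(\delta-c)T})$. Taking $\epsilon=e^{-cT/5}$ proves the product case.

In general we may assume $f\ge0$. The space $(\partial\Omega,\varrho)$ is a bounded subset of $\operatorname{End}V$. So it has a partition of unity by $O(\epsilon^{-C})$ functions of norm $O(\epsilon^{-1})$ whose supports have diameter at most $\epsilon$. On each product of two supports, bound $f$ and $u$ above and below by constants, and apply the product case. The total error is $O_u\big(\|f\|(\epsilon+\epsilon^{-C}e^{-cT})e^{\delta T}\big)$. Take $\epsilon$ to be a small power of $e^{-T}$. ∎

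**Stability.** Proposition 7.2 remains true, with a smaller $c$, after the following changes.

* For generic $\gamma$, change the summand by $O(\|f\|e^{-c|\gamma|})$, and the quantity compared with $T$ by $O(e^{-c|\gamma|})$.
* For other $\gamma$, change them by $O(\|f\|)$ and $O(1)$ respectively.

Indeed, the non-generic elements with $|\gamma|\le T+C$, and all elements with $|\gamma|\le T/2$, number $O(e^{(\delta-c)T})$. The remaining elements that cross the cutoff are counted by the proposition with $f=1$ at the times $T\pm Ce^{-cT/2}$.

**Proof of Theorem A(iii).** Let $\xi$ and $\xi'$ be the endpoints of the rays through $\gamma y$ from $x$ and from $o$ respectively. Both lie in $\mathcal O_R(\gamma)$, where $R=d(o,x)+d(o,y)$. Moreover,
$$\beta_{\xi'}(x,o)\le d(x,\gamma y)-d(o,\gamma y)\le\beta_\xi(x,o).$$
Apply Lemma 7.1(a), and argue in the same way for $d(y,\gamma^{-1}o)-|\gamma|$. For generic $\gamma$ this gives
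$$d(x,\gamma y)=|\gamma|+\beta_{\xi_\gamma}(x,o)+\beta_{\eta_\gamma}(y,o)+O_{x,y}(e^{-c|\gamma|}).$$
By the definition of $d$, the Euclidean distance from $\gamma y$ to $\xi'$ is $O(e^{-2d(o,\gamma y)})$. So $(\gamma y,\gamma^{-1}x)$ is within $O_{x,y}(e^{-c|\gamma|})$ of $(\xi_\gamma,\eta_\gamma)$.

Apply Proposition 7.2 and stability with $f(\eta,\xi)=\Phi(\xi,\eta)$ and $u(\eta,\xi)=\beta_\xi(x,o)+\beta_\eta(y,o)$. Since $e^{-\delta u}d\mu\,d\mu=d\mu_x(\xi)\,d\mu_y(\eta)$, this proves (iii). ∎

**Proof of Theorem A(iv).** Define a flow-invariant measure by $\mathcal M_T(F)=\sum\int_{\mathfrak c}F$. The sum is over the pairs $(\mathfrak c,k)$ with $\mathfrak c\in\mathcal P(T)$, $k\ge1$ and $k\ell(\mathfrak c)\le T$.

*Step 1: local test functions.* Let $\psi$ be Lipschitz on $\mathcal N$ and supported in $\operatorname{supp}\psi_*$. Extend $f(\eta,\xi)=\int\psi(\eta,\xi,s)\,ds$ to a Lipschitz function on $\partial\Omega\times\partial\Omega$, of norm $O(\|\psi\|)$ and supported in $\{Q\ge2c_0\}$ for a fixed $c_0>0$. Unfolding gives
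$$\mathcal M_T(\bar\psi)=\sum_\gamma f(\gamma^-,\gamma^+).$$
Here $\gamma$ runs over the elements that translate an axis $(\gamma^-\gamma^+)$ meeting $\Gamma K'$ by a length $\ell(\gamma)\in(0,T]$. Torsion does not affect this identity. If the pointwise stabiliser of an axis has order $j$, then the axis is counted $j$ times on unfolding, and exactly $j$ elements realise each translation along it.

Whenever $f(\gamma^-,\gamma^+)\ne0$, the axis passes within bounded distance of $o$. Then $\ell(\gamma)=|\gamma|+O(1)$ and $\gamma^\pm\in\mathcal O_R(\gamma^{\pm1})$. If $\gamma$ is also large and generic, Lemma 7.1(a) gives $Q(\eta_\gamma,\xi_\gamma)\ge c_0$.

Conversely, let $\gamma$ be large and generic with $Q(\eta_\gamma,\xi_\gamma)\ge c_0$. By Lemmas 7.1(b) and 2.1(a), $\gamma$ is a contraction of $\{Q(\cdot,\eta_\gamma)\ge c_0/2\}$ into itself. So it has a fixed point $\gamma^+$ within $O(e^{-c|\gamma|})$ of $\xi_\gamma$. Likewise it has a fixed point $\gamma^-$ within $O(e^{-c|\gamma|})$ of $\eta_\gamma$. It translates $(\gamma^-\gamma^+)$ by
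$$\ell(\gamma)=\sigma(\gamma,\gamma^+)=|\gamma|+q(\eta_\gamma,\xi_\gamma)+O(e^{-c|\gamma|}).$$
This axis meets $\Gamma K'$ by Lemma 2.2, since $N(\gamma)$ is large.

Proposition 7.2 and stability, with $u=\max(q,\frac12\log c_0)$, now give
$$\mathcal M_T(\bar\psi)=\delta^{-1}e^{\delta T}\bar m(\bar\psi)+O(e^{(\delta-c)T}\|\psi\|).\tag{7.1}$$

*Step 2: long excursions.* Suppose that $(\mathfrak c,k)$ occurs in $\mathcal M_T$ and that $\mathfrak c$ meets $Z_n$. Some lift of $\mathfrak c$ makes an excursion from $K'$ to $hK'$, with $h\in\Gamma_{K'}$ and $|h|\ge n-2R_1$. An element $\gamma$ translating this lift by $k\ell(\mathfrak c)$ determines $(\mathfrak c,k)$. It satisfies $|h|+|h^{-1}\gamma|\le T+4R_1$. By (3.1), for every $\epsilon>0$,
$$\mathcal M_T(Z_n)\le C_\epsilon T\sum_{h\in\Gamma_{K'},\ |h|\ge n-2R_1}e^{(\delta+\epsilon)(T-|h|)}\le C_\epsilon'Te^{(\delta+\epsilon)T-(\delta-s_1)n}.$$

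*Step 3: conclusion.* Combine this bound with (6.1), (7.1) and (3.2). Take $n=\lfloor\epsilon'T\rfloor$ with $\epsilon'$ small, and then take $\epsilon<(\delta-s_1)\epsilon'$. We obtain
$$\mathcal M_T(F)=\delta^{-1}e^{\delta T}\bar m(F)+O(e^{(\delta-c)T}\|F\|).$$

By discreteness, the periods of the orbits meeting $K'$ are bounded below. So the terms with $k\ge2$ have total mass at most $CT\mathcal M_{T/2}(1)=O(Te^{\delta T/2})$. The same asymptotic formula therefore holds for $\sum_{\mathfrak c\in\mathcal P(T)}\int_{\mathfrak c}F$. Partial summation against $1/\ell(\mathfrak c)$ gives (iv), because $\frac{d}{dT}\operatorname{li}(e^{\delta T})=e^{\delta T}/T$. ∎
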